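\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[plain]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setenumerate[0]{label=\textup{(\alph*)}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fJ}{\mathfrak{J}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
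\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Counting polynomials with alternating Galois group,\\ uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11R32, 11C08. Secondary: 11N36, 11R29, 11R45.}
\keywords{Random polynomials, square discriminant, Galois theory, geometric sieve, zero estimates}

\begin{abstract}
We prove that a random monic integer polynomial of degree $n$ and height at most $H$ has Galois group $A_n$ with probability at most $H^{-n/150}$, provided that $n \geq C$ and $H \geq n^C$ for an effective absolute constant $C$. Up to the constant $1/150$, this is the decay conjectured in fixed degree by Bary-Soroker, Ben-Porath and Matei. The same bound holds for irreducible polynomials whose discriminant lies in any given square class. The main step is a geometric sieve for the discriminant that saves a positive power of $H^n$, where Ekedahl's sieve saves at most $H$.
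\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and main result}
Choose $f$ uniformly at random among the monic polynomials of degree $n$ with integer coefficients in $[-H,H]$. Write $G_f$ for its Galois group over $\Q$ and $\Delta(f)$ for its discriminant. Van der Waerden \cite{VdW} conjectured that, for fixed $n$ and growing $H$, the event $G_f \neq S_n$ is dominated by the reducible polynomials, which occur with probability $\asymp H^{-1}$ when $n \geq 3$. The hardest group to exclude is the alternating group $A_n$, since it is separated from $S_n$ only by the condition that $\Delta(f)$ be a square. Bhargava \cite{Bhargava} proved that $\Prob(G_f = A_n) \ll_n H^{-1}$. The strong form of the conjecture, which asks for $o(H^{-1})$, is the subject of recent work of Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman \cite{Strong}, based on a twisted Chowla conjecture over function fields.

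The truth should be far smaller than $H^{-1}$. Bary-Soroker, Ben-Porath and Matei \cite{BBM} conjecture that
\begin{equation} \label{eq:BBM}
\Prob(G_f = A_n) \ll_{n,\epsilon} H^{-n/2+\epsilon} \qquad (n \geq 4),
\end{equation}
and they prove that $\Prob(G_f = A_n) \gg_n H^{-3n/4}$. So the exponent is expected to be linear in $n$. The preprint \cite{UBL} approaches the problem in fixed degree through a uniform version of the Bombieri--Lang conjecture. A proof of that conjecture was announced in December 2026; see the introduction of \cite{Unif}.

Much less is known when the degree is allowed to grow. As Hokken \cite{Hokken} points out, the estimates in fixed degree do not transfer, because their implied constants depend on $n$; he counts the square discriminants among the reciprocal and skew-reciprocal polynomials with coefficients $\pm 1$. Bary-Soroker and Goldgraber \cite{BG} show that $G_f = S_n$ with probability tending to $1$ if $H$ tends to infinity with $n$. Blachar, Breuillard and Kozma \cite{BBK} bound the probability of a square discriminant by $O(1/\log n)$ when $H$ is fixed and large enough.

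Our main result gives an exponent linear in $n$, with no constant depending on the degree.

\begin{theorem} \label{thm:main}
There is an effectively computable absolute constant $C$ such that
\begin{equation*}
\Prob(G_f = A_n) \leq H^{-n/150}
\end{equation*}
for all integers $n \geq C$ and $H \geq n^C$.
\end{theorem}

The proof does not use the Bombieri--Lang conjecture or Vojta's conjecture. For a fixed degree, those statements can be expected to give better exponents than ours. They are, however, ineffective and carry no information on the dependence on $n$, whereas Theorem~\ref{thm:main} applies as soon as the height exceeds a fixed power of the degree. We have not optimised the constant $1/150$. The method reaches neither the exponent in \eqref{eq:BBM} nor the case of bounded $H$.

Theorem~\ref{thm:main} comes from a statement about ramification. Let $\PP = \PP_n(H)$ be the set of \emph{irreducible} monic polynomials of degree $n$ with integer coefficients in $[-H,H]$. For $f \in \PP$, let $D_f$ be the absolute value of the discriminant of the number field $K_f = \Q[X]/(f)$.

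\begin{theorem} \label{thm:ram}
There is an effectively computable absolute constant $C$ with the following property. Let $n \geq C$ and $H \geq n^C$, and let $d$ be an integer with $1 \leq |d| \leq H^{3n}$. Then there are at most $H^{0.993n}$ polynomials $f \in \PP$ such that every prime dividing $D_f$ exactly once also divides $d$.
\end{theorem}

\begin{corollary} \label{cor:main}
Let $C$ be sufficiently large, $n \geq C$ and $H \geq n^C$.
\begin{enumerate}
\item The probability that $G_f$ is a primitive group other than $S_n$ is at most $H^{-n/150}$.
\item For each nonzero integer $d$, the probability that $f$ is irreducible and $\Delta(f)/d$ is a rational square is at most $H^{-n/150}$.
\item The polynomials $f \in \PP$ give rise to at least $H^{n/150}$ distinct quadratic fields $\Q(\sqrt{\Delta(f)})$.
\end{enumerate}
\end{corollary}

For comparison, the bounds of Dietmann, Ostafe and Shparlinski \cite{DOS} for a prescribed square class of the discriminant, in fixed degree, save less than a factor $H$.

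\subsection*{Outline}
As in \cite{Bhargava}, we distinguish cases according to the size of $D_f$, and use that $f$ has a triple root or two double roots modulo each odd prime whose square divides $D_f$. If $D_f$ is large, these congruence conditions are restrictive. The difficulty is that their modulus can be as large as $H^{n-1}$, far outside the range in which $f$ is equidistributed.

In \S\ref{sec:counting} we bound the number of irreducible polynomials in an ideal of $\Z[X]$. This handles moduli up to a small power of $H^n$. Larger moduli may be prime, so they cannot be split, and there are too many of them for a union bound. We treat them as an incidence problem, using the tools collected in \S\ref{sec:aux}. In \S\ref{sec:large} we attach to a whole box of polynomials one interpolation matrix over $\Z[t_1]$ or $\Z[t_1,t_2]$. Each exceptional polynomial in the box produces a closed point at which the rank of this matrix is at most half its generic value. A zero estimate shows that these points are isolated, and a B\'ezout inequality then bounds their number, whatever the size of the primes below them. These estimates are combined in \S\ref{sec:sieve}, which also deals with wild ramification.

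Polynomials with small $D_f$ are counted in \S\ref{sec:small} by mixed traces, a technique developed for counting number fields by Ellenberg and Venkatesh \cite{EV}, Couveignes \cite{Couveignes}, and Lemke Oliver and Thorne \cite{LOT}. The powers of a root of $f$ supply almost all of the traces, so four auxiliary elements suffice in every degree. The proofs are completed in \S\ref{sec:proof}.

\subsection*{A geometric sieve}
For a prime $p$, let $\ind_p(f)$ be $n$ minus the number of distinct roots of $f$ in $\overline{\FF}_p$. The condition $\ind_p(f) \geq 2$ has codimension two. Ekedahl's sieve \cite{Ekedahl}, in the quantitative form of \cite{BhargavaSieve}, shows that it holds for some $p > M$ with probability $O_n(M^{-1} + H^{-1})$. The second term does not improve however large $M$ is. Our argument removes this limitation.

\begin{theorem} \label{thm:sieve}
Let $C$ be sufficiently large, $n \geq C$ and $H \geq n^C$. Then at most $H^{0.993n}$ polynomials $f \in \PP$ satisfy
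\begin{equation*}
\prod_{p \,:\, \ind_p(f) \geq 2} p^{\ind_p(f)} \geq H^{n/40}.
\end{equation*}
\end{theorem}

Some restriction such as irreducibility is needed here, as the multiples of $X^3$ show.

\subsection*{Notation}
From now on $n$ and $H$ are integers with $n \geq C$ and $H \geq n^C$, where $C$ is large. Implied constants are absolute and effective unless stated otherwise. We write $o(n)$ for a quantity of absolute value at most $\epsilon n$, where $\epsilon > 0$ can be made as small as we please by increasing $C$, uniformly in all other parameters. Thus $n^{O(n)}$ and $H^{O(1)}$ are both $H^{o(n)}$, and so is the number $\tau(d)$ of divisors of an integer $1 \leq |d| \leq H^{3n}$.

The \emph{height} $\|g\|$ of an integer polynomial is the largest absolute value of its coefficients, and its \emph{length} is the sum of these absolute values. We put
\begin{equation*}
\BB(m,B) = \{ g \in \Z[X] \mid \deg g < m, \ \|g\| \leq B \}.
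\end{equation*}
The index of an ideal $I$ is $N(I)$. For a monic polynomial $G$ over a field, $\rad G$ is the product of its distinct monic irreducible factors. For a subset $S$ of an abelian group, $jS$ is the set of sums of $j$ elements of $S$, and $S \bmod V$ is the image of $S$ modulo a subgroup $V$. We recall that $f \in \PP$ has Mahler measure $M(f) \leq \sqrt{n+1}\,H$, so that $|\Delta(f)| \leq n^n M(f)^{2n-2} \leq H^{3n}$.

\section{A counting proposition} \label{sec:counting}

One expects an ideal $I$ to contain a proportion $1/N(I)$ of all polynomials. In this section we prove an upper bound of nearly this strength for irreducible polynomials, valid when $N(I)$ is a small power of $H^n$.

\begin{proposition} \label{prop:ideal}
Let $I \subset \Z[X]$ be an ideal of finite index.
\begin{enumerate}
\item If $I$ contains a nonzero polynomial $u$ of degree at most $e < n$ and height at most $2H$, then $|\PP \cap I| \leq (12nH)^n N(I)^{-n/(n+e)}$.
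\item If $N(I) = H^{\ell n}$ with $0 \leq \ell < 1$, then $|\PP \cap I| \leq H^{n/(1+\ell) + o(n)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we may assume that $\deg u = e$ and that $I$ contains some $f \in \PP$. Let $\Lambda$ be the lattice of elements of $I$ of degree less than $n+e$. It has index $N(I)$ in $\Z^{n+e}$, because $f$ is monic. Since $f$ is irreducible, it is coprime to $u$. Hence the polynomials $X^i f$ for $0 \leq i < e$ and $X^j u$ for $0 \leq j < n$ are $n+e$ linearly independent elements of $\Lambda$ of height at most $2H$. It follows that $\Lambda$ has a fundamental domain inside $[-2nH,2nH]^{n+e}$. Comparing volumes gives
\begin{equation} \label{eq:volume}
|I \cap \BB(n+e,4nH)| \leq (12nH)^{n+e}/N(I).
\end{equation}

For $j \geq 0$, let $A_j$ be the set of coefficients of $X^j$ in the elements of $I \cap \BB(j+1,2H)$. Multiplication by $X$ shows that $A_j \subset A_{j+1}$. For each $a \in A_j$, choose an element $g_{j,a}$ of $I \cap \BB(j+1,2H)$ with this coefficient. The sum $\sum_{j<n+e} g_{j,a_j}$ lies in $I \cap \BB(n+e,4nH)$, and it determines the $a_j$ one at a time from the top. So $\prod_{j<n+e} |A_j|$ is at most the right-hand side of \eqref{eq:volume}.

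On the other hand, if two elements of $\PP \cap I$ agree in all degrees above $j$, then their coefficients of $X^j$ differ by an element of $A_j$. Therefore
\begin{equation*}
|\PP \cap I| \leq \prod_{j<n} |A_j| \leq \Big( \prod_{j<n+e} |A_j| \Big)^{n/(n+e)},
\end{equation*}
where the second inequality holds because $|A_j|$ is nondecreasing. This proves (a).

For (b), take $e = \lfloor \ell n \rfloor$. As $(2H+1)^{e+1} > N(I)$, two elements of $\BB(e+1,H)$ are congruent modulo $I$. Apply (a) to their difference.
\end{proof}

\section{Tangencies and zero estimates} \label{sec:aux}

This section contains four lemmas that are used in \S\ref{sec:large}. They are independent of one another.

\subsection*{Tangencies}
The first lemma is a version, for graphs of polynomials, of the tangency bound of Ellenberg, Solymosi and Zahl \cite{ESZ}, and the proof follows their idea. We need it with no restriction on the number of curves in terms of the characteristic. For $x \in \overline{\FF}_p$, write $J_x(g) = (g(x),g'(x))$.

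\begin{lemma} \label{lem:tangent}
Let $p > n$ be a prime and let $S \subset \overline{\FF}_p[X]$ be a finite set of polynomials of degree at most $n$. Then
\begin{equation*}
\sum_{x \in \overline{\FF}_p} \big( |S| - |J_x(S)| \big) \leq 4 n^{3/2} |S|^{3/2}.
\end{equation*}
\end{lemma}

\begin{proof}
By induction on $|S|$, it suffices to find $g_0 \in S$ such that $J_x(g_0) \in J_x(S \setminus \{g_0\})$ for at most $4n^{3/2}|S|^{1/2}$ values of $x$.

Let $P \in \overline{\FF}_p[X,Y,Z]$ be nonzero, of least total degree $E$, such that $P(X,g,g') = 0$ for all $g \in S$. A polynomial of degree at most $E$ with this property exists as soon as $\binom{E+3}{3} > |S|(nE+1)$, so $1 \leq E \leq 4\sqrt{n|S|}$.

We may assume that the partial derivative $P_Z$ is nonzero. Indeed, suppose $P_Z = 0$. Differentiating the identities $P(X,g,g')=0$ shows that $P^* = P_X + ZP_Y$ satisfies them too. It has degree at most $E$, and $P^*_Z = P_Y$. If $P_Y \neq 0$, we replace $P$ by $P^*$. If $P_Y = 0$, then $P^* = P_X$ has degree less than $E$ and must be zero. Then $P$ is a $p$-th power, contradicting the minimality of $E$.

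Again by minimality, there is $g_0 \in S$ with $P_Z(X,g_0,g_0') \neq 0$. This polynomial has at most $nE$ roots. Now let $J_x(g) = J_x(g_0)$ with $g \in S \setminus \{g_0\}$, and let $e \geq 2$ be the order of vanishing of $h = g-g_0$ at $x$. Since $e \leq n < p$, the order of $h'$ is exactly $e-1$. By Taylor's formula,
\begin{equation*}
0 = P(X,g,g') - P(X,g_0,g_0') \equiv P_Z(X,g_0,g_0')\,h' \pmod{(h,h'^2)}.
\end{equation*}
Both $h$ and $h'^2$ vanish to order at least $e$ at $x$. Hence $x$ is a root of $P_Z(X,g_0,g_0')$.
\end{proof}

\subsection*{A zero estimate}
The next lemma is a special case of the zero estimates of Masser and W\"ustholz \cite{MW}. We give the standard argument, since we also need it in positive characteristic.

\begin{lemma} \label{lem:zero}
Let $E$ be a positive integer and $F$ an algebraically closed field of characteristic zero or greater than $E$. Let $S \subset F^r$ be a finite set containing $0$. If a nonzero polynomial $P$ of degree at most $E$ vanishes on $rS$, then there is a proper linear subspace $V \subset F^r$ such that $|S \bmod V| \leq E^{\codim V}$.
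\end{lemma}

\begin{proof}
For $0 \leq j \leq r$, let $Z_j$ be the set of $y \in F^r$ such that $P(y+s) = 0$ for all $s \in jS$. Then $Z_0 \supset \dots \supset Z_r \ni 0$ and $Z_{j+1} + S \subset Z_j$. Since $\dim Z_0 = r-1$, there is $j < r$ with $\dim Z_j = \dim Z_{j+1}$. Call this dimension $e$, let $Y$ be a component of $Z_{j+1}$ of dimension $e$, and put $V = \{v \in F^r \mid Y+v = Y\}$.

Let $v \in V$ be nonzero and $y \in Y$. The equations defining $Z_{j+1}$ have degree at most $E$ and vanish on $y + \Z v$, which has more than $E$ points. So they vanish on the line $y + Fv$. The closure of $Y + Fv$ is thus an irreducible subset of $Z_{j+1}$ containing $Y$, and equals $Y$. This shows that $V$ is a linear subspace, of dimension at most $e < r$.

The translates $Y+s$ with $s \in S$ are $e$-dimensional components of $Z_j$, and $|S \bmod V|$ of them are distinct. By B\'ezout's theorem, $Z_j$ has at most $E^{r-e} \leq E^{\codim V}$ such components.
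\end{proof}

To apply Lemma~\ref{lem:zero}, we must control the size of $S$ modulo every subspace. When $S$ lies in an algebra and is nearly invariant under multiplication by a generator, the following lemma reduces this to ideals.

\begin{lemma} \label{lem:stable}
Let $R$ be an algebra of dimension at most $4$ over a field, generated by a unit $X$. Let $\xi$ be a random element of $R$ taking finitely many values. For a linear subspace $V \subset R$, let $\psi(V)$ be the Shannon entropy of $\xi \bmod V$. Suppose that $\theta, \lambda > 0$ are such that $|\psi(XV) - \psi(V)| \leq \lambda$ for all subspaces $V$, and $\psi(V) \geq \theta \codim V$ for all ideals $V$. Then
\begin{equation*}
\psi(V) \geq \theta \codim V - 16\lambda \qquad \text{for all subspaces } V.
\end{equation*}
\end{lemma}

\begin{proof}
The pair $(\xi \bmod V, \xi \bmod V')$ carries the same information as $\xi \bmod V \cap V'$, and each of its entries determines $\xi \bmod V+V'$. Submodularity of entropy therefore gives
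\begin{equation*}
\psi(V \cap V') + \psi(V+V') \leq \psi(V) + \psi(V').
\end{equation*}
The function $\Phi(V) = \theta \codim V - \psi(V) + \lambda (\dim V)^2$ takes finitely many values. Let $V$ maximise it. If $XV \neq V$, then $V \cap XV$ and $V + XV$ have dimensions $\dim V - t$ and $\dim V + t$ for some $t \geq 1$. In that case
\begin{equation*}
\Phi(V \cap XV) + \Phi(V+XV) \geq \Phi(V) + \Phi(XV) + 2\lambda t^2 \geq 2\Phi(V) + \lambda,
\end{equation*}
which is impossible. So $V$ is an ideal, and $\max \Phi = \Phi(V) \leq 16\lambda$.
\end{proof}

\subsection*{Isolated points}
The last lemma is an elementary arithmetic B\'ezout inequality.

\begin{lemma} \label{lem:bezout}
Let $a,b \geq 1$ be real and let $\kappa$ be a positive integer. Let $\fJ \subset A = \Z[t_1,\dots,t_s]$ be generated by finitely many polynomials of degree at most $a$ and length at most $e^b$. Suppose that $\fm_1,\dots,\fm_\nu$ are distinct maximal ideals of $A$, each of which is a minimal prime over $\fJ$ and satisfies $\fJ \subset \fm_i^\kappa$. Then
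\begin{equation*}
\nu \kappa^{s+1} \log 2 \leq (s+1) a^s b.
\end{equation*}
\end{lemma}

\begin{proof}
Let $A'$ be the localisation of $A$ at the complement of $\fm_1 \cup \dots \cup \fm_\nu$. By minimality, $A'/\fJ A'$ is a quotient of $A/(\fm_1 \cdots \fm_\nu)^c$ for some $c$. So it is finite, and has a set of representatives $\mathscr{R} \subset A$. Let $F_1,\dots,F_q$ be the given generators. By induction on $j$, every element of $A'$ is congruent modulo $\fJ^j A'$ to a sum
\begin{equation*}
\sum_{e_1 + \dots + e_q < j} r_e F_1^{e_1} \cdots F_q^{e_q} \qquad (r_e \in \mathscr{R}).
\end{equation*}
Let $j$ tend to infinity with all other data fixed; implied constants in this proof may depend on these data. Such a sum has degree at most $ja + O(1)$ and length at most $e^{jb + O(\log j)}$. Counting all polynomials with these properties gives
\begin{equation*}
\log |A'/\fJ^j A'| \leq \frac{(ja)^s}{s!} \, jb + O(j^s \log j).
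\end{equation*}
On the other hand, $A'/\fJ^j A'$ surjects onto $\prod_i A/\fm_i^{\kappa j}$. Each local ring $A_{\fm_i}$ is regular of dimension $s+1$, so the logarithm of the size of this product is at least $\nu \binom{\kappa j+s}{s+1} \log 2$. Compare the coefficients of $j^{s+1}$.
\end{proof}

\section{The large primes} \label{sec:large}

Throughout this section and the next, we put
\begin{equation*}
m = \lfloor n/5 \rfloor, \qquad B = \lfloor H^{1/5} \rfloor, \qquad \text{so that} \qquad B^m = H^{n/25 + o(n)}.
\end{equation*}
Call an element $x \in \overline{\FF}_p$ \emph{free} if $w(x) \neq 0$ for every nonzero $w \in \BB(m,3B)$. Our aim is the following proposition. Note that in part (b) the prime may depend on $f$ and may be arbitrarily large.

\begin{proposition} \label{prop:free}
Each of the following sets has at most $H^{0.992n + o(n)}$ elements:
\begin{enumerate}
\item for any given prime $p > n$, the set of $f \in \PP$ with a free multiple root in $\overline{\FF}_p$;
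\item the set of $f \in \PP$ for which there is a prime $p > n$ such that $f$ has two distinct free multiple roots in $\overline{\FF}_p$, or a free root in $\FF_p$ of multiplicity at least three.
\end{enumerate}
\end{proposition}

We count in small boxes. Put
\begin{equation*}
k = \lfloor m/50 \rfloor, \qquad U = \lfloor B^{1/50} \rfloor, \qquad B_0 = \lfloor B/(2kU) \rfloor.
\end{equation*}
A \emph{cell} is a set $f_0 + \BB(m-k,B_0)$, where $f_0 \in \Z[X]$ is monic of degree $n$ and height at most $H$. The set $\PP$ is covered by at most
\begin{equation} \label{eq:cells}
(3H)^n B_0^{-(m-k)} = H^{n+o(n)} B^{-(49/50)^2 m}
\end{equation}
cells. Fix a cell and its centre $f_0$, and put $\Gamma = \BB(m,B)$. We shall use two immediate consequences of the definitions. First,
\begin{equation} \label{eq:product}
u g_1 \in \Gamma \qquad \text{for all } u \in \BB(k,2U) \text{ and } g_1 \in \BB(m-k,B_0).
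\end{equation}
Second, a free element is a root of at most one polynomial in the cell.

\subsection*{A single prime}

\begin{lemma} \label{lem:single}
For each prime $p > n$, at most $H^{o(n)} B^{m/2}$ polynomials in the cell have a free multiple root in $\overline{\FF}_p$.
\end{lemma}

\begin{proof}
We may assume that a free element exists, so that $p > 3B$. Then $\Gamma \cup (f_0+\Gamma)$ reduces modulo $p$ to a set $S$ of size $2|\Gamma|$. Suppose that $x$ is a multiple root of $f_0+g_1$, where $g_1 \in \BB(m-k,B_0)$. For every $g \in \BB(m,B/2)$ we have $J_x(f_0+g) = J_x(g-g_1)$ and $g - g_1 \in \Gamma$. Hence $|S| - |J_x(S)| \geq B^m$. By Lemma~\ref{lem:tangent}, there are at most $4n^{3/2} (2|\Gamma|)^{3/2} B^{-m} = H^{o(n)} B^{m/2}$ such $x$. Each free one belongs to at most one polynomial in the cell.
\end{proof}

\subsection*{All primes at once}

\begin{lemma} \label{lem:all}
The cell contains at most $H^{o(n)} B^{3m/4}$ elements of the set in Proposition~\ref{prop:free}(b).
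\end{lemma}

\begin{proof}
We treat the two kinds of multiple roots in parallel. For a triple root, put $r = 3$ and $Q = (X-t_1)^3$. For two multiple roots, put $r = 4$ and $Q = (X-t_1)^2(X-t_2)^2$. In both cases $Q$ has degree $r$ and coefficients in $A = \Z[t_1,\dots,t_{r-2}]$. Define
\begin{equation*}
L_0 = (13B)^m, \qquad E = \lceil (48L_0)^{1/r} \rceil, \qquad L = \binom{E+r}{r},
\end{equation*}
so that $L \geq 2L_0$ and $E^r \leq (14B)^m$.

We may restrict to primes $p > E$. Indeed, for $r = 4$ the primes $p \leq E$ contribute at most $E H^{o(n)} B^{m/2} = H^{o(n)} B^{3m/4}$ polynomials, by Lemma~\ref{lem:single}. For $r = 3$, evaluation at a free element of $\FF_p$ is injective on $\Gamma$, so $p \geq |\Gamma| > E$.

For each $f$ to be counted, choose a prime $p > E$ and free roots $x_1,\dots,x_{r-2}$ as in the statement. Let $\fm_f$ be the kernel of the map $A \to \overline{\FF}_p$ sending $t_i$ to $x_i$. It is a maximal ideal, and $Q$ divides $f$ modulo $\fm_f$. Since $f(t_1) \in \fm_f$ and $x_1$ is free, distinct polynomials in the cell give distinct ideals.

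\smallskip
\emph{Step 1: the interpolation matrix.} Consider the set
\begin{equation*}
\Sigma = \{ uf_0 + g \mid u \in \BB(k,U), \ g \in \Gamma \}.
\end{equation*}
For $h \in \Z[X]$, let $\rho(h) \in A^r$ be the vector of coefficients of the remainder of $h$ on division by $Q$. Let $\mathscr{M}$ be the matrix over $A$ whose rows are indexed by $h \in r\Sigma$, whose columns are indexed by the $L$ monomials of degree at most $E$ in $r$ variables, and whose entries are the values of these monomials at $\rho(h)$. Let $\fJ$ be the ideal generated by the $L \times L$ minors of $\mathscr{M}$. It depends on the cell but not on $f$.

Each $h \in r\Sigma$ has degree less than $2n$ and height at most $H^2$. So the coordinates of $\rho(h)$ have degree at most $2n$ and length at most $2n \cdot 16^{2n} H^2 \leq H^n$. Consequently the minors have degree at most $a$ and length at most $e^b$, where
\begin{equation} \label{eq:ab}
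a = 2nLE, \qquad b = 2nLE \log H.
\end{equation}

\smallskip
\emph{Step 2: the rank drops at $\fm_f$.} Write $f = f_0+g_1$ with $g_1 \in \BB(m-k,B_0)$. An element $h = uf_0+g$ of $r\Sigma$ is congruent modulo $f$ to $g - ug_1$, which lies in $\BB(m,6B)$. So $\mathscr{M}$ has at most $L_0$ distinct rows modulo $\fm_f$. In any $L \times L$ submatrix we can therefore, by subtracting rows from one another, make $L - L_0$ rows vanish modulo $\fm_f$. Hence
\begin{equation} \label{eq:drop}
\fJ \subset \fm_f^{L-L_0}, \qquad L - L_0 \geq L/2.
\end{equation}

\smallskip
\emph{Step 3: the set $\Sigma$ does not collapse near $\fm_f$.} Let $\fp$ be a prime ideal of $A$ strictly contained in $\fm_f$. Let $F$ be an algebraic closure of the fraction field of $A/\fp$; its characteristic is $0$ or $p$. Put $R = F[X]/(Q)$. The maximal ideals of $R$ are generated by the elements $X - t_i$. Since the $x_i$ are free, a nonzero $w \in \BB(m,3B)$ has $w(t_i) \notin \fm_f$ for all $i$. Thus every such $w$ is a unit in $R$, and in particular $X$ is a unit.

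We claim that the map $(u,g) \mapsto uf_0+g$ from $\BB(k,U) \times \Gamma$ to $R$ is injective. Suppose that $uf_0+g = 0$ in $R$, where $u \in \BB(k,2U)$ and $g \in \BB(m,2B)$. Evaluating at $t_1$ and reducing modulo $\fm_f$ shows that $g - ug_1$ vanishes at $x_1$. By \eqref{eq:product} this polynomial lies in $\BB(m,3B)$, so it is zero. Hence $uf = 0$ in $R$. If $u \neq 0$, then $u$ is a unit in $R$, so $Q$ divides $f$ over $F$. In characteristic $0$ this contradicts the separability of $f$. In characteristic $p$ it makes all $t_i$ algebraic over $\FF_p$, so that $\fp$ is maximal, again a contradiction. Therefore $u = g = 0$, proving the claim.

\smallskip
\emph{Step 4: the rank is full at $\fp$.} Let $\xi$ be the image in $R$ of $uf_0+g$, with $u \in \BB(k,U)$ and $g \in \Gamma$ independent and uniform. We check the hypotheses of Lemma~\ref{lem:stable} with
\begin{equation*}
\theta = (m \log B + k \log U)/r, \qquad \lambda = 2 \log B.
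\end{equation*}
By Step 3, $\psi(0) \geq r\theta$. A nonzero proper ideal $V$ contains no unit, so $\Gamma$ injects into $R/V$. Conditioning on $u$ gives $\psi(V) \geq m \log B \geq (r-1)\theta \geq \theta \codim V$.

Next, let $\xi_0$ be obtained from $\xi$ by omitting the constant terms of $u$ and $g$. Both $\xi$ and $X\xi$ are distributed as the sum of $\xi_0$ and an independent variable taking at most $(2U+1)(2B+1) \leq B^2$ values. So modulo any subspace, the entropies of $\xi$ and $X\xi$ both exceed that of $\xi_0$ by an amount between $0$ and $\lambda$. Modulo $XV$, these two entropies are $\psi(XV)$ and $\psi(V)$. Hence $|\psi(XV)-\psi(V)| \leq \lambda$.

As $m$ and $B$ are large and $k \log U \geq (m \log B)/3000$, we have
\begin{equation*}
\theta - \log E \geq (k \log U - m \log 14)/r > 32 \log B.
\end{equation*}
Lemma~\ref{lem:stable} now gives, for every proper subspace $V$ of $R$,
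\begin{equation*}
\log |\Sigma \bmod V| \geq \psi(V) \geq \theta \codim V - 32 \log B > \codim V \cdot \log E.
\end{equation*}
Identify $R$ with $F^r$ by means of $\rho$. Since $p > E$, Lemma~\ref{lem:zero} shows that no nonzero polynomial of degree at most $E$ vanishes on the image of $r\Sigma$. In other words, $\mathscr{M}$ has rank $L$ over $F$, and $\fJ \not\subset \fp$.

\smallskip
\emph{Step 5: counting.} By Step 4 and \eqref{eq:drop}, each $\fm_f$ is a minimal prime over $\fJ$. Apply Lemma~\ref{lem:bezout} with $s = r-2$, with $\kappa = L-L_0$, and with $a$ and $b$ as in \eqref{eq:ab}. The powers of $L$ cancel, and the number of ideals $\fm_f$ is
\begin{equation*}
\ll (nE)^{r-1} \log H \leq H^{o(n)} B^{(r-1)m/r} \leq H^{o(n)} B^{3m/4}. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Multiply the bounds of Lemma~\ref{lem:single} and Lemma~\ref{lem:all} by the number of cells \eqref{eq:cells}. Since $(49/50)^2 - 3/4 > 1/5$, the result is at most $H^{n+o(n)} B^{-m/5} = H^{0.992n+o(n)}$.
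\end{proof}

\section{The sieve} \label{sec:sieve}

In this section we show that the two kinds of ramification that could make $D_f$ large in Theorem~\ref{thm:ram} are both rare. Put $p_0 = 2^{100}$; smaller primes will be estimated trivially.

\subsection*{Multiple roots}
Let $d$ be an integer with $1 \leq |d| \leq H^{3n}$. Call a prime $p \geq p_0$ \emph{relevant} for $f$ if $\ind_p(f) \geq 2$ or $p \mid d$, and define
\begin{equation*}
s_d(f) = \prod_{p \text{ relevant}} p^{\ind_p(f)}.
\end{equation*}

\begin{proposition} \label{prop:sieve}
At most $H^{0.992n+o(n)}$ polynomials $f \in \PP$ satisfy $s_d(f) \geq H^{n/50}$.
\end{proposition}

Write $\bar f$ for the reduction of $f$ modulo $p$. A \emph{multiple factor} of $f$ at $p$ is a monic irreducible $\pi \in \FF_p[X]$ with $\pi^2 \mid \bar f$. Its \emph{norm} is $N(\pi) = p^{\deg \pi}$, and we call it \emph{large} if $N(\pi) > H^{n/15}$. Since $\FF_p[X]/(\pi)$ is a quotient of $\Z[X]/(f,f')$, we always have $N(\pi) \leq |\Delta(f)| \leq H^{3n}$. The next two lemmas treat the cases not covered by \S\ref{sec:large}.

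\begin{lemma} \label{lem:nolarge}
At most $H^{0.992n+o(n)}$ polynomials $f \in \PP$ satisfy $s_d(f) \geq H^{n/50}$ and have no large multiple factor at a relevant prime.
\end{lemma}

\begin{proof}
Given such an $f$, consider families $(G_p)$, indexed by the relevant primes, in which $G_p$ is a monic divisor of $\bar f/\rad \bar f$, and $\deg G_p \neq 1$ unless $p \mid d$. Put $q = \prod_p p^{\deg G_p}$. The choice $G_p = \bar f/\rad \bar f$ gives $q = s_d(f)$. Choose a family with $q$ minimal subject to $q \geq H^{n/50}$.

We claim that $q \leq H^{2n/15}$. If one irreducible factor can be removed from some $G_p$ without violating the condition on the degrees, then minimality gives $q < H^{n/50} H^{n/15}$. Otherwise each $G_p \neq 1$ is a product of two linear factors, and so has $p \leq H^{n/15}$. If there is only one such prime, then $q = p^2 \leq H^{2n/15}$. If there are several and $p$ is one of them, then by minimality both $p^2$ and $q/p^2$ are less than $H^{n/50}$. This proves the claim.

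Put $q' = \prod_p p^{\deg \rad G_p}$, a divisor of $q$. The polynomial $f$ lies in the ideal $I$ of polynomials divisible by $G_p \rad G_p$ modulo $p$ for every $p$, and $N(I) = qq'$. Given $q$ and $q'$, there are at most $q'$ choices for the radicals, and at most $\prod_p 2^{\deg G_p} \leq q^{1/100}$ choices for the multiplicities. Write $q = H^{xn}$ and $q' = H^{yn}$, so that $0 \leq y \leq x \leq 2/15$. By Proposition~\ref{prop:ideal}(b), the pair $(q,q')$ accounts for at most $H^{\gamma n + o(n)}$ polynomials, where
\begin{equation*}
\gamma = \frac{x}{100} + y + \frac{1}{1+x+y} \leq \frac{101x}{100} + \frac{1}{1+2x}.
\end{equation*}
The inequality holds because the middle expression increases with $y$.

Each $q$ has $H^{o(n)}$ divisors $q'$. Moreover $q$ is the product of a divisor of $d$ and a squarefull number, so it takes $O(\tau(d) Z^{1/2})$ values up to $Z$. Summing over dyadic ranges of $q$, we obtain the exponent
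\begin{equation*}
\max_{1/50 \leq x \leq 2/15} \Big( \frac{151x}{100} + \frac{1}{1+2x} \Big).
\end{equation*}
The function is convex, and its values at the endpoints are $0.9917\ldots$ and $0.9908\ldots$.
\end{proof}

\begin{lemma} \label{lem:notfree}
At most $H^{0.99n+o(n)}$ polynomials $f \in \PP$ have a large multiple factor $\pi$ at some prime $p$ such that $p \leq H$ or a root of $\pi$ is not free.
\end{lemma}

\begin{proof}
First let $p \leq H$. The condition $\pi^2 \mid \bar f$ determines the lowest $2\deg \pi$ coefficients of $f$ modulo $p$ in terms of the others. It therefore holds for at most $2^n (2H+1)^n N(\pi)^{-2}$ polynomials. Summing over all large $\pi$ of degree at most $n$ and all $p \leq H$ gives $H^{14n/15+o(n)}$.

Now let $p > H$, and suppose that a nonzero $w \in \BB(m,3B)$ vanishes at a root of $\pi$. Then $w$ is nonzero modulo $p$ and divisible by $\pi$. Consider a dyadic range $Z < N(\pi) \leq 2Z$, where $Z = H^{\mu n}$ and $1/15 \leq \mu \leq 3$. There are $H^{n/25+o(n)}$ choices for $w$, at most $2Z$ for $p$, and then at most $n$ for $\pi$. The ideal $(p,\pi^2)$ of $\Z[X]$ has index $N(\pi)^2$. It contains both $f$ and $w^2$, and $w^2$ has degree at most $2n/5$ and height at most $H$.

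If $\mu \leq 1/5$, Proposition~\ref{prop:ideal}(b) bounds the contribution of this range by $H^{\gamma n+o(n)}$ with
\begin{equation*}
\gamma = \frac{1}{25} + \mu + \frac{1}{1+2\mu}.
\end{equation*}
This is convex in $\mu$, with values $0.9890\ldots$ at $1/15$ and $0.9542\ldots$ at $1/5$. If $\mu > 1/5$, Proposition~\ref{prop:ideal}(a) with $u = w^2$ gives $\gamma = 1/25 + \mu + 1 - 10\mu/7 < 0.96$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
By the last two lemmas, we may assume that $f$ has a large multiple factor $\pi$ at a relevant prime $p > H$, and that the roots of all large multiple factors of $f$ at $p$ are free. There are $H^{o(n)}$ primes dividing $d$, so the case $p \mid d$ is covered by Proposition~\ref{prop:free}(a).

Otherwise $\ind_p(f) \geq 2$. If $\deg \pi \geq 2$, then two roots of $\pi$ are distinct free multiple roots of $f$. If $\deg \pi = 1$, then $p > H^{n/15}$, so every multiple factor at $p$ is large and every multiple root is free. Then either $f$ has two distinct multiple roots, or the root of $\pi$ has multiplicity at least three. In each case Proposition~\ref{prop:free}(b) applies.
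\end{proof}

\subsection*{Wild ramification}
In fixed degree, the primes $p \leq n$ contribute a bounded factor to $D_f$. In our range this factor could dominate, so it needs its own estimate.

For a prime $\fp$ of $K_f$ above $p$, let $e_\fp$ be its ramification index, $r_\fp$ its residue degree, and $\delta_\fp$ its exponent in the different. By \cite[Theorem~III.2.6]{Neukirch},
\begin{equation} \label{eq:different}
e_\fp - 1 \leq \delta_\fp \leq e_\fp - 1 + e_\fp v_p(e_\fp),
\end{equation}
with $\delta_\fp = e_\fp - 1$ if and only if $p \nmid e_\fp$. Put $j_\fp = \lfloor \delta_\fp/e_\fp \rfloor$, so that $p^{j_\fp} \leq e_\fp \leq n$. Define
\begin{equation*}
W_p(f) = \prod_{\fp \mid p} p^{j_\fp e_\fp r_\fp} \leq n^n, \qquad W(f) = \prod_{p \geq p_0} W_p(f).
\end{equation*}

\begin{proposition} \label{prop:wild}
At most $H^{0.991n+o(n)}$ polynomials $f \in \PP$ satisfy $W(f) \geq H^{n/100}$.
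\end{proposition}

\begin{proof}
Since $W_p(f) = H^{o(n)}$, we can choose a set $S$ of primes in $[p_0,n]$ such that $w = \prod_{p \in S} W_p(f)$ equals $H^{n/100+o(n)}$. Let $p \in S$. The monic irreducible factors of $f$ over $\Q_p$ correspond to the primes $\fp \mid p$. For $j \geq 1$, let $h_j \in \Z_p[X]$ be the product of those with $j_\fp = j$. Put $s_{p,j} = \deg h_j$ and $g_j = \prod_{i \geq j} h_i$. Then $f$ lies in the ideal
\begin{equation*}
I_p = \Z[X] \cap \bigcap_{j \geq 1} (p^j,g_j),
\end{equation*}
which depends only on the polynomials $h_j \bmod p^j$. Each element of $\Z_p[X]$ can be written uniquely as $c_0 g_1 + \sum_{i \geq 1} c_i g_{i+1}$, with $c_i \in \Z_p[X]$ and $\deg c_i < \deg h_i$ for $i \geq 1$. It lies in $(p^j,g_j)$ if and only if $p^j \mid c_i$ for all $i \geq j$. Hence $N(I_p) = \prod_j p^{j s_{p,j}} = W_p(f)$, and $I = \bigcap_{p \in S} I_p$ has index $w$.

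We now count the possible ideals $I$. There are at most $n$ pairs $(p,j)$ with $p^j \leq n$, so there are $H^{o(n)}$ choices for $S$ and the degrees $s_{p,j}$. Fix these, and consider $h = h_j$ of degree $s > 0$. If $j_\fp = j$, then $p^j$ divides the local different at $\fp$, so the trace from the completed ring of integers to $\Z_p$ takes values in $p^j\Z_p$. The power sums of the roots of $h$ are sums of such traces. They are also the coefficients of $h'/h$ as a series in $X^{-1}$. Hence $h' \equiv 0 \bmod{p^j}$.

It follows that $p^j \mid s$, and that for $1 \leq i < s$ the coefficient of $X^i$ in $h$ has at most $p^{v_p(i)}$ possible values modulo $p^j$. The constant term has $p^j \leq p^{v_p(s)}$ possible values. So there are at most $p^{v_p(s!)} \leq p^{s/(p-1)}$ choices for $h \bmod p^j$, and at most $w^{1/(p_0-1)}$ choices for $I$. By Proposition~\ref{prop:ideal}(b), each $I$ contains at most $H^{100n/101+o(n)}$ elements of $\PP$. Since $100/101 < 0.9902$, the result follows.
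\end{proof}

\section{Fields of small discriminant} \label{sec:small}

It remains to count the polynomials for which $D_f$ is small. It is important that the exponent of $Y$ in the following bound does not grow with $n$.

\begin{proposition} \label{prop:small}
For every $Y \geq 1$, at most $H^{n/2+o(n)} Y^{16}$ polynomials $f \in \PP$ satisfy $D_f \leq Y$.
\end{proposition}

We first find a fractional ideal with a short basis. Below, $\sigma$ runs over the $n$ complex embeddings of a number field $K$, and $\fd$ is the different of $K$. A \emph{weight} is a family of positive real numbers $(t_\sigma)$ with $t_{\bar\sigma} = t_\sigma$.

\begin{lemma} \label{lem:balanced}
Let $K$ be a number field of degree $n$ whose discriminant has absolute value $D$. There are a fractional ideal $\fa$, a weight $(t_\sigma)$, and a $\Q$-basis $\omega_1,\dots,\omega_n \in \fa$ of $K$ such that
\begin{equation*}
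|\sigma \omega_i| \leq t_\sigma \text{ for all } i \text{ and } \sigma, \qquad \prod_\sigma t_\sigma \leq n^{O(n)} N(\fa) D^{1/2+1/200}.
\end{equation*}
\end{lemma}

\begin{proof}
Stark \cite{Stark} proved that the residue of $\zeta_K$ at $1$ is at least $c/(n \cdot n! \, D^{1/n})$, for an effective absolute constant $c > 0$. By the class number formula, the class number and regulator of $K$ thus satisfy
\begin{equation} \label{eq:stark}
h_K R_K \geq n^{-O(n)} D^{1/2-1/n}.
\end{equation}
Put $Z = n^{-C_1 n} D^{1/2-1/200}$, where $C_1$ is a large absolute constant. For each ideal $\fb$ in a set of representatives of the class group, consider the weights $(s_\sigma)$ with $\prod_\sigma s_\sigma = Z N(\fb)$, modulo multiplication by $(|\sigma \eta|)$ for units $\eta$. Let $\varrho$ be the unit rank. As coordinates, take $\log s_\sigma$ at real places and $2\log s_\sigma$ at complex places, omitting one place. The pairs $(\fb,(s_\sigma))$ then form a space of total volume $h_K R_K$.

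Call a pair \emph{occupied} if some nonzero $x \in \fb$ has $|\sigma x| \leq s_\sigma$ for all $\sigma$. In that case $x\fb^{-1}$ is an integral ideal of norm at most $Z$, so no pair is occupied if $Z < 1$. Suppose $Z \geq 1$. The ideal $x\fb^{-1}$ determines $\fb$, and determines $x$ up to a unit. The weights that a given $x$ occupies form a simplex of volume at most $(\log Z)^\varrho/\varrho!$. With $\epsilon = 1/1000$, this volume is at most $\epsilon^{-n} Z^\epsilon$, and there are at most $\zeta(1+\epsilon)^n Z^{1+\epsilon}$ integral ideals of norm at most $Z$. So the occupied pairs have volume at most $e^{O(n)} Z^{1.002}$. By \eqref{eq:stark}, this is less than $h_K R_K$ if $C_1$ is large enough.

Choose a pair that is not occupied. The lattice $\fb$ has no nonzero vector of length at most $1$ for the Euclidean norm $(\sum_\sigma |\sigma x|^2/s_\sigma^2)^{1/2}$. Its dual for the trace pairing is $\fa = (\fd\fb)^{-1}$, with the norm $(\sum_\sigma s_\sigma^2 |\sigma x|^2)^{1/2}$. By Banaszczyk's transference theorem \cite{Banaszczyk}, the product of the first minimum of a Euclidean lattice of rank $n$ and the last minimum of its dual is at most $n$. So $\fa$ contains $n$ independent vectors of length at most $n$. Take $t_\sigma = n/s_\sigma$. Then $\prod_\sigma t_\sigma = n^n/(Z N(\fb)) = n^n D N(\fa)/Z$, as required.
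\end{proof}

Put $J = 2\lceil n/20 \rceil - 1$. Let $\mathscr{V}$ be the space of complex polynomials in $x$ and $y = (y_1,y_2,y_3)$ that have degree at most $J$ in $x$ and total degree at most $7$ in $y$. Its dimension is $O(n)$.

\begin{lemma} \label{lem:hermite}
For any distinct $x_1,\dots,x_n \in \Cc$, there are points $z_1,\dots,z_n \in \Cc^3$ such that the values and first partial derivatives at the points $(x_i,z_i)$ are $5n$ linearly independent functionals on $\mathscr{V}$.
\end{lemma}

\begin{proof}
The cubics in three variables form a space of dimension $20$. So there are points $b_1,\dots,b_{20} \in \Cc^3$ and cubics $\ell_1,\dots,\ell_{20}$ such that $\ell_\nu(b_\mu)$ is $1$ for $\nu = \mu$ and $0$ otherwise. Split the indices $i$ into $20$ groups of size at most $\lceil n/20 \rceil$, and put $z_i = b_\nu$ for $i$ in the $\nu$-th group. For polynomials $u_0,\dots,u_3$ of degree at most $J$, the polynomial
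\begin{equation*}
\ell_\nu(y)^2 \Big( u_0(x) + \sum_{l=1}^3 u_l(x) (y_l - b_{\nu,l}) \Big)
\end{equation*}
lies in $\mathscr{V}$. It vanishes together with its first derivatives at the points of the other groups. By Hermite interpolation in $x$, the second factor can have arbitrary values and first derivatives at the points of the $\nu$-th group. As $\ell_\nu(b_\nu) = 1$, so can the product.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $f \in \PP$ with $D_f \leq Y$, and let $\alpha \in K_f$ be the class of $X$. Take $\fa$, $(t_\sigma)$ and $\omega_i$ as in Lemma~\ref{lem:balanced}, and put $x_\sigma = \sigma\alpha$. By Lemma~\ref{lem:hermite}, there is a set $\mathscr{E}$ of $5n$ monomials in $\mathscr{V}$ for which the determinant of their values and first derivatives at the points $(x_\sigma,z_\sigma)$ is a nonzero polynomial in the coordinates of the $z_\sigma$. This polynomial has degree at most $35n$.

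Put $\beta_0 = \omega_1$ and $\beta_l = \sum_i c_{l,i} \omega_i$ for $l = 1,2,3$, and specialise to
\begin{equation*}
z_\sigma = (\sigma\beta_1,\sigma\beta_2,\sigma\beta_3)/\sigma\beta_0.
\end{equation*}
The $z_\sigma$ are related to the $c_{l,i}$ by an invertible linear change of variables over $\Cc$. So we can choose integers $0 \leq c_{l,i} \leq 35n$ for which the determinant is nonzero. Then $\beta_l \in \fa$ and $|\sigma\beta_l| \leq 35n^2 t_\sigma$ for $0 \leq l \leq 3$.

By Minkowski's theorem, there is a nonzero $\gamma \in (\fd\fa^7)^{-1}$ such that
\begin{equation*}
|\sigma\gamma| \leq T \max(1,|\sigma\alpha|)^{-J} t_\sigma^{-7} \qquad \text{for all } \sigma,
\end{equation*}
provided that the product of the right-hand sides is at least $D_f^{1/2} N(\fd\fa^7)^{-1}$. This condition reads
\begin{equation*}
T^n \geq M(f)^J D_f^{-1/2} \Big( N(\fa)^{-1} \prod_\sigma t_\sigma \Big)^7.
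\end{equation*}
It is satisfied by a number $T \geq 1$, independent of $f$, with $T^n = n^{O(n)} H^J Y^{3.035}$.

Put $w_\sigma = \sigma(\gamma\beta_0^7)$, which is nonzero. For a monomial $P = x^i y_1^{j_1} y_2^{j_2} y_3^{j_3}$ in $\mathscr{E}$, we have
\begin{equation} \label{eq:traces}
\sum_\sigma w_\sigma P(x_\sigma,z_\sigma) = \Tr\big( \gamma \alpha^i \beta_0^{7-j_1-j_2-j_3} \beta_1^{j_1} \beta_2^{j_2} \beta_3^{j_3} \big).
\end{equation}
The element inside the trace lies in $\fd^{-1}$, because $\alpha$ is integral. Hence \eqref{eq:traces} is an integer, and it has absolute value at most $n(35n^2)^7 T$.

Regard \eqref{eq:traces}, for $P \in \mathscr{E}$, as $5n$ equations in the $5n$ complex unknowns $(w_\sigma,x_\sigma,z_\sigma)$. At our solution, the Jacobian is $\pm \prod_\sigma w_\sigma^4$ times the determinant considered above, so it is nonzero and the solution is isolated. There are $e^{O(n)}$ choices for $\mathscr{E}$ and $n^{O(n)} T^{5n}$ choices for the integers on the right-hand sides. For each choice, B\'ezout's theorem leaves at most $(J+8)^{5n} = n^{O(n)}$ isolated solutions. A solution determines $f = \prod_\sigma (X-x_\sigma)$. So the number of $f$ is at most $n^{O(n)} H^{5J} Y^{16}$, and $5J \leq n/2+5$.
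\end{proof}

\section{Proof of the main results} \label{sec:proof}

We first prove Theorem~\ref{thm:ram}, and then deduce the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Let $f \in \PP$ be such that every prime dividing $D_f$ exactly once divides $d$. We claim that
\begin{equation} \label{eq:factor}
D_f \leq H^{o(n)} s_d(f) W(f).
\end{equation}
Let $p$ be a prime. The ring of integers of $K_f$ has $\sum_{\fp \mid p} r_\fp$ homomorphisms to $\overline{\FF}_p$, and every homomorphism from $\Z[X]/(f)$ to $\overline{\FF}_p$ extends to one of them. Therefore
\begin{equation} \label{eq:index}
\sum_{\fp \mid p} r_\fp (e_\fp - 1) = n - \sum_{\fp \mid p} r_\fp \leq \ind_p(f).
\end{equation}
Since $v_p(D_f) = \sum_{\fp \mid p} r_\fp \delta_\fp$ and $\delta_\fp \leq e_\fp - 1 + j_\fp e_\fp$, the $p$-part of $D_f$ is at most $p^{\ind_p(f)} W_p(f)$. In particular it is at most $(pn)^n$, so the primes $p < p_0$ together contribute $H^{o(n)}$.

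Now let $p \geq p_0$ divide $D_f$. If $\ind_p(f) \leq 1$, then \eqref{eq:index} gives $e_\fp \leq 2 < p$ for all $\fp \mid p$. By \eqref{eq:different} and \eqref{eq:index}, we then have $v_p(D_f) = 1$, so that $p \mid d$. Thus $p$ is relevant in all cases, and \eqref{eq:factor} follows.

By \eqref{eq:factor}, at least one of the inequalities
\begin{equation*}
s_d(f) \geq H^{n/50}, \qquad W(f) \geq H^{n/100}, \qquad D_f \leq H^{0.03n+o(n)}
\end{equation*}
holds. By Propositions~\ref{prop:sieve}, \ref{prop:wild} and~\ref{prop:small}, the number of $f$ is at most
\begin{equation*}
H^{0.992n+o(n)} + H^{0.991n+o(n)} + H^{0.98n+o(n)}.
\end{equation*}
This is less than $H^{0.993n}$ once $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main} and Theorem~\ref{thm:main}]
There are more than $H^n$ polynomials in our probability space, and $0.007 > 1/150$. So a set of at most $H^{0.993n}$ polynomials has probability at most $H^{-n/150}$.

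For (a), note that $f$ is irreducible if $G_f$ is primitive. Suppose that a prime $p$ divides $D_f$ exactly once. By \eqref{eq:different}, exactly one prime of $K_f$ above $p$ is ramified, and it has ramification index $2$ and residue degree $1$. So an inertia group at $p$ acts on the roots of $f$ through a transposition. By Jordan's theorem, a primitive group containing a transposition is $S_n$. Hence (a) follows from Theorem~\ref{thm:ram} with $d = 1$. Since $A_n$ is primitive, Theorem~\ref{thm:main} follows from (a).

For (b), we may take $d$ squarefree. If $f \in \PP$ and $\Delta(f)/d$ is a square, then $d$ divides $\Delta(f)$, so $|d| \leq H^{3n}$. As $|\Delta(f)|/D_f$ is a square, every prime dividing $D_f$ exactly once divides $d$. By Theorem~\ref{thm:ram}, there are at most $H^{0.993n}$ such $f$.

For (c), the polynomials that are Eisenstein at $2$ show that $|\PP| \geq H^n/3$. By the bound just proved, their discriminants lie in at least $H^{0.007n}/3 \geq H^{n/150}+1$ square classes. Distinct nontrivial classes give distinct quadratic fields.
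\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
The primes $p < p_0$ contribute at most $e^{O(n)} = H^{o(n)}$ to the product in the statement. So the hypothesis implies $s_1(f) \geq H^{n/50}$, and Proposition~\ref{prop:sieve} applies.
\end{proof}

\end{document}
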